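\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\cg}{\operatorname{cong}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\route}{\mathsf{R}}

\title{Semi-Oblivious Routing in Directed Graphs\\ Needs Superpolynomially Many Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{semi-oblivious routing} fixes a set of candidate paths before the traffic is known, and then spreads the traffic over these paths optimally. In undirected graphs with edge capacities, polynomially many paths keep the congestion within a factor $O(\log n)$ of the optimum. For directed graphs, [Hajiaghayi, Kleinberg, and Leighton, SODA 2007] showed that $O(n^{1/5})$ paths per pair cannot give a subpolynomial competitive ratio. It has remained open whether a larger polynomial number of paths can.

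We show that no polynomial suffices. There are directed acyclic graphs with unit capacities in which \emph{every} path system of polynomial size has competitive ratio at least $n^{1/40}$. There are also such graphs in which a polylogarithmic ratio requires $\exp(n^{\Omega(1/\log\log n)})$ paths.

We then show that both bounds fail in undirected graphs with polynomially bounded \emph{vertex} capacities, although these graphs share the $\Omega(\sqrt n)$ lower bound for oblivious routing with directed graphs. There, polynomially many paths give ratio $O(n^{\epsilon})$ for any constant $\epsilon>0$, and $\exp(2^{O(\sqrt{\log n})})$ paths give ratio $O(\log^3 n)$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study congestion minimization in a capacitated network $G=(V,E)$ with $n=|V|$ vertices. A \emph{demand} $d$ asks for $d(v,w)\ge 0$ units of flow from $v$ to $w$, for each pair of distinct vertices. The \emph{congestion} of a flow is the largest ratio of load to capacity, and $\opt(d)$ is the least congestion of a flow that routes $d$.

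A \emph{path system} is a set $\PP$ of simple paths, and its \emph{size} is $|\PP|$. Let $\cg(\PP,d)$ be the least congestion of a flow that routes $d$ using only paths of $\PP$, or $\infty$ if there is no such flow. The system is \emph{$C$-competitive} if
\[
\cg(\PP,d)\le C\cdot\opt(d)
\]
for every demand $d$ that can be routed in $G$. The least such $C$ is its \emph{competitive ratio}. Thus the paths are chosen without knowledge of $d$, while the sending rates may depend on all of $d$.

\paragraph{Oblivious routing.}
In an \emph{oblivious} routing the rates are fixed in advance too: each pair always uses the same unit flow, scaled by its demand. R\"acke~\cite{Rac02,Rac08} proved that every undirected edge-capacitated graph has an $O(\log n)$-competitive oblivious routing. Nothing like this holds in more general networks. The ratio can be $\Omega(\sqrt n)$ in directed graphs~\cite{ACFKR03}, and also in undirected graphs with vertex capacities~\cite{HKRL07}.

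\paragraph{Semi-oblivious routing.}
Hajiaghayi, Kleinberg, and Leighton~\cite{HKL07} defined a \emph{semi-oblivious routing} to be a path system of polynomial size. Since a flow decomposes into at most $|E|$ paths, this is a relaxation of oblivious routing. The model has since been used in traffic engineering, where installing a path is slow and changing a rate is fast~\cite{Kum18}.

For undirected edge-capacitated graphs the model is well understood. Polynomial size cannot give a ratio below $\Omega(\log n/\log\log n)$ in the worst case~\cite{HKL07}. Zuzic, Haeupler, and Roeyskoe~\cite{ZHR23} showed that $O(\log n)$ paths per pair already give a polylogarithmic ratio on $\{0,1\}$-demands.

\paragraph{Directed graphs.}
The relaxation has the most to offer in directed graphs, where oblivious routing fails. Here~\cite{HKL07} ruled out a subpolynomial ratio only for systems with $O(n^{1/5})$ paths per pair. A related bound concerns \emph{load-balancing sparsifiers}~\cite{KR13}, which can be viewed as path systems for two-hop networks with one sink. Assadi et al.~\cite{ABLLW25} proved that these may need $n^{1+\Omega(\epsilon^2)}$ edges for ratio $n^{1/4-O(\epsilon)}$.

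Neither bound excludes, say, $n^{10}$ paths. To our knowledge, the following question has been open since the model was introduced.
\begin{quote}
\emph{Does every directed graph have a path system of polynomial size and competitive ratio $n^{o(1)}$?}
\end{quote}

\subsection{Our Contribution}

The answer is negative. Moreover, the exponent in the ratio does not depend on the polynomial that bounds the size.

\begin{theorem}[Polynomially many paths]\label{thm:poly}
For infinitely many $n$, there is an $n$-vertex directed acyclic graph with unit edge capacities in which every path system of size at most $n^{\kappa(n)}$ has competitive ratio at least $n^{1/40}$. Here $\kappa(n)=(\log n)^{\Omega(1/\log\log\log n)}$, which tends to infinity.
\end{theorem}

We made no attempt to optimize the constant $1/40$. For smaller ratios, the number of paths that is needed grows very quickly.

\begin{theorem}[Paths needed for a small ratio]\label{thm:small}
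Let $n$ be sufficiently large, and let $\log n\le C\le n^{1/72}$. There is an $n$-vertex directed acyclic graph with unit edge capacities in which every $C$-competitive path system has size at least
\[
\exp\left(n^{1/(72\log C)}\right).
\]
\end{theorem}

In particular, a polylogarithmic ratio requires $\exp(n^{\Omega(1/\log\log n)})$ paths, and quasi-polynomially many paths can give no ratio better than $n^{\Omega(1/\log\log n)}$. For comparison, a simple acyclic graph has at most $2^n$ paths in total. Both theorems hold even for demands in which each vertex sends or receives at most one unit, and even against an integral optimum.

The $\Omega(\sqrt n)$ bound for oblivious routing does not distinguish directed graphs from undirected graphs with vertex capacities. Our last theorem shows that semi-oblivious routing does.

\begin{theorem}[Vertex capacities]\label{thm:vertex}
Let $G$ be an undirected $n$-vertex graph whose vertices have positive integer capacities bounded by a fixed polynomial in $n$.
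\begin{enumerate}
\item For every constant $0<\epsilon\le 1$, there is an $O(n^\epsilon)$-competitive path system of size $n^{2^{O(1/\epsilon)}}$.
\item There is an $O(\log^3 n)$-competitive path system of size $\exp(2^{O(\sqrt{\log n})})$.
\end{enumerate}
\end{theorem}

The first part is a short step from the flow shortcuts of Haeupler, Long, Saranurak, and Wang~\cite{HLSW25}, and the second part needs an additional idea. The table summarizes the worst-case bounds.

\begin{center}
\small
\begin{tabular}{l|l|l}
Network & Ratio with polynomial size & Size for polylogarithmic ratio\\ \hline
Undirected, edge capacities & $O(\log n)$~\cite{Rac08} & polynomial~\cite{Rac08}\\
Undirected, vertex capacities & $O(n^\epsilon)$ for every $\epsilon>0$ & at most $\exp(2^{O(\sqrt{\log n})})$\\
Directed & at least $n^{1/40}$ & at least $\exp(2^{\Omega(\log n/\log\log n)})$
\end{tabular}
\end{center}

\subsection{Preliminaries}

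\paragraph{Notation.}
Logarithms are in base $2$, and $[k]=\{1,\dots,k\}$. The order $q$ of a finite field is always a power of two, and we fix a bijection between $\F_q$ and $\{0,1\}^{\log q}$, so that a field element has $\log q$ \emph{bits}. For capacities $c$ and a vertex set $S$, we write $c(S)=\sum_{v\in S}c(v)$.

\paragraph{Flows.}
A flow assigns nonnegative values to paths. With edge capacities, a path loads each of its edges. With vertex capacities, it loads each of its vertices, including the two ends. In intermediate steps we also allow single-vertex paths, and walks that load a vertex once per visit. Shortening a walk to a simple path increases no load. A \emph{unit flow} from $x$ to $y$ is a probability distribution on finitely many $x$-$y$ walks.

\paragraph{Induced matchings.}
A matching in a graph is \emph{induced} if the graph has no other edge between the matched vertices. An \emph{$(N,r,t)$-RS graph}, after Ruzsa and Szemer\'edi~\cite{RS78}, is a bipartite graph with $N$ vertices on each side whose edge set is a disjoint union of $t$ induced matchings with $r$ edges each.

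\subsection{Technical Overview}

\paragraph{A chain of binary choices.}
In our hard graphs, each commodity crosses $L$ stages and picks one of two branches in each stage. For each string $\sigma\in\{0,1\}^L$ we build a demand for which branch $\sigma_g$ of stage $g$ is good and the other branch is bad. If a system has fewer than $\exp(L/8)$ paths, then there is a $\sigma$ for which each of its paths takes a bad branch in a quarter of the stages. So we need $L$ to be much larger than $\log n$.

\paragraph{Making a branch bad.}
One could occupy the bad branch with local traffic, but the optimum has to carry that traffic too, and so the gap is small. We instead make the long commodities collide with \emph{each other}. The set of active commodities must then encode $\sigma$ in such a way that every single bit decides on which side the collisions occur.

Take a polynomial $f$ of degree $r$ over $\F_q$ whose coefficients spell out $\sigma$. A commodity is a pair (point, value), and it is active if the value agrees with $f$. In one stage we fix a direction in which the restriction of $f$ to every line has the same leading coefficient, which is a piece of $\sigma$. There is a bottleneck edge for each line in this direction and each univariate polynomial on it. A commodity that guesses the leading coefficient must pass through the bottlenecks of \emph{all} polynomials that agree with its value and \emph{contradict} its guess. After a correct guess it meets only false polynomials, each of which agrees with at most $r$ active commodities. After a wrong guess it also meets the true polynomial, which agrees with $q$ of them.

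This gives Theorem~\ref{thm:small}. For Theorem~\ref{thm:poly} the gap must be a fixed power of $n$. We replace $f$ by a linear map whose support is an RS graph, so that one stage can examine a constant fraction of the coordinates at once.

Restriction to lines is the classical way to decode Reed--Muller codes locally~\cite{BF90}. Hoppenworth, Long, Mahabadi, and Tarnawski~\cite{HLMT26} used point values and line polynomials to hide a polynomial in a directed graph, in their lower bound for online network design. Braverman and He~\cite{BH25} obtained network coding gaps from locally decodable codes. RS graphs and their relatives underlie the sparsification lower bounds of~\cite{GKK12,ABLLW25}.

\paragraph{Keeping commodities in their lanes.}
A commodity could leave a shared bottleneck on the lane of an inactive commodity, and then it would avoid the collisions. To prevent this, we give each lane a direction vector from a strictly convex set, so that a path reaches its sink only if it never changes direction. This device goes back to Behrend~\cite{Beh46}, and was used to force unique paths by Hesse~\cite{Hes03} and by Coppersmith and Elkin~\cite{CE06}. The labeling schemes of~\cite{CGKT07} serve a similar purpose.

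\paragraph{Vertex capacities.}
In an undirected graph we can use a hierarchy of expander decompositions, and route obliviously inside each expander. Following~\cite{HLSW25}, with $h$ levels every path splits into fewer than $2^h$ segments, each of which has both ends in one expander. Listing all sequences of segment ends gives the first part of Theorem~\ref{thm:vertex}.

A polylogarithmic ratio needs almost $\log n$ levels, and then $2^h$ is too large. We regroup the expanders by the \emph{number of vertices} below them. This leaves only about $\sqrt{\log n}$ ranks, and each connected piece of one rank meets only $2^{O(\sqrt{\log n})}$ expanders. That is few enough to enumerate every rounded traffic matrix between these expanders and to store an optimal flow for each.

\subsection{Organization}

Section~\ref{sec:reduction} defines congestion codes and turns any such code into a hard directed graph. Sections~\ref{sec:rm} and~\ref{sec:rs} construct two codes, which prove Theorems~\ref{thm:small} and~\ref{thm:poly}. Section~\ref{sec:vertex} proves Theorem~\ref{thm:vertex}. Appendix~\ref{app:decomp} contains the standard decomposition lemma used there.

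\section{From Congestion Codes to Directed Graphs}\label{sec:reduction}

Both lower bounds use the following object as a black box. A \emph{test} on a finite set $U$ is a partition of $U$, and we call its parts \emph{blocks}.

\begin{definition}[Congestion code]\label{def:code}
Let $L,\ell,D,Q$ be positive integers. An \emph{$(L,\ell,D,Q)$-congestion code} over $U$ consists of a nonempty set $X_\sigma\subseteq U$ for each $\sigma\in\{0,1\}^L$, and a list $\Pi_{g,b}$ of $\ell$ tests for each $g\in[L]$ and $b\in\{0,1\}$. For all $\sigma$ and $g$ we require the following.
\begin{description}
\item[Light:] Every block of every test in $\Pi_{g,\sigma_g}$ contains at most $D$ points of $X_\sigma$.
\item[Heavy:] The set $X_\sigma$ is covered by at most $|X_\sigma|/Q$ blocks of tests in $\Pi_{g,1-\sigma_g}$.
\end{description}
\end{definition}

The blocks in the cover may come from different tests of the list. Note that the lists do not depend on $\sigma$.

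\begin{theorem}[Codes give hard graphs]\label{thm:reduction}
Suppose that there is an $(L,\ell,D,Q)$-congestion code over a set of size $u$, and let $T=L(\ell+1)$. Then there is a simple directed acyclic graph with unit edge capacities and at most $6T^3u^4$ vertices in which every path system with fewer than $\exp(L/8)$ paths has competitive ratio at least $Q/(4D)$.
\end{theorem}

The theorem follows from Lemmas~\ref{lem:opt} and~\ref{lem:system} below, applied to the following graph.

\subsection{The Graph}

Identify $U$ with $\{0,1,\dots,u-1\}$. Define the group of \emph{positions} and the \emph{direction} of $x\in U$ by
\[
\Gamma=\Z_{Tu}\times\Z_{Tu^2}\qquad\text{and}\qquad v_x=(x,x^2)\in\Gamma .
\]

\begin{description}
\item[Junctions:] For all $0\le g\le L$, $x\in U$, and $p\in\Gamma$, there is a vertex $J(g,x,p)$.

\item[Gates:] For all $g\in[L]$, $b\in\{0,1\}$, $i\in[\ell]$, and $p\in\Gamma$, and for each block $B$ of the $i$th test of $\Pi_{g,b}$, there is a \emph{gate} $(g,b,i,B,p)$. It is an edge from a new vertex, its \emph{entrance}, to another new vertex, its \emph{exit}.

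\item[Links:] Fix $g\in[L]$, $b\in\{0,1\}$, and $x\in U$. Let $B_i$ be the block that contains $x$ in the $i$th test of $\Pi_{g,b}$. For every $p\in\Gamma$ we add the following edges, called \emph{links with label $x$}:
\begin{align*}
J(g-1,x,p)&\ \to\ \text{entrance of }(g,b,1,B_1,p+v_x),\\
\text{exit of }(g,b,i,B_i,p)&\ \to\ \text{entrance of }(g,b,i+1,B_{i+1},p+v_x)\qquad(1\le i<\ell),\\
\text{exit of }(g,b,\ell,B_\ell,p)&\ \to\ J(g,x,p+v_x).
\end{align*}
\end{description}

The gates and links with indices $(g,b)$ form \emph{branch $b$ of stage $g$}. The \emph{position} of a vertex is its last index. A gate keeps the position, and a link with label $x$ adds $v_x$ to it. The graph is acyclic, and it is simple because different labels have different directions. A test has at most $u$ blocks, so the number of vertices is at most
\[
\big((L+1)u+4L\ell u\big)\cdot|\Gamma|\le 6L\ell u\cdot T^2u^3\le 6T^3u^4 .
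\]

For $x\in U$ and $p\in\Gamma$, the \emph{commodity} $(x,p)$ has source $J(0,x,p)$ and sink $J(L,x,p+Tv_x)$. For $\tau\in\{0,1\}^L$, let $P(x,p,\tau)$ be the path that starts at this source, uses only links with label $x$, and takes branch $\tau_g$ in each stage $g$. It has $T$ links, so it ends at the sink. In stage $g$ it passes through one gate for each test of $\Pi_{g,\tau_g}$, and the block of that gate is the one containing $x$.

\begin{lemma}[No change of lanes]\label{lem:rigid}
Every path from the source to the sink of commodity $(x,p)$ equals $P(x,p,\tau)$ for some $\tau\in\{0,1\}^L$.
\end{lemma}

\begin{proof}
Such a path crosses each stage along one branch, so it has exactly $T$ links. Let their labels be $x_1,\dots,x_T$. Comparing the positions of the two ends gives
\[
\sum_j x_j\equiv Tx \pmod{Tu}\qquad\text{and}\qquad \sum_j x_j^2\equiv Tx^2\pmod{Tu^2}.
\]
In each congruence, both sides are nonnegative and smaller than the modulus. Hence both are equalities of integers, and
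\[
\sum_j(x_j-x)^2=Tx^2-2x\cdot Tx+Tx^2=0 .
\]
So every label is $x$. At most one link with label $x$ leaves any exit, and therefore the path is determined by its branches.
\end{proof}

\subsection{The Demands}

For $\sigma\in\{0,1\}^L$, the demand $d_\sigma$ asks for one unit of each commodity $(x,p)\in X_\sigma\times\Gamma$. These commodities have distinct sources and distinct sinks.

\begin{lemma}[The optimum is small]\label{lem:opt}
For every $\sigma$, the demand $d_\sigma$ has an integral routing with congestion at most $D$.
\end{lemma}

\begin{proof}
Send each commodity $(x,p)$ along $P(x,p,\sigma)$. Consider an edge $e$. All paths from a source to the tail of $e$ have the same number $j$ of links. If $P(x,p,\sigma)$ uses $e$, then the tail of $e$ has position $p+jv_x$. So for each $x$, at most one commodity $(x,p)$ uses $e$.

If $e$ is a link, then $x$ must be its label, and the load is at most $1$. If $e$ is a gate that carries flow, then it has the form $(g,\sigma_g,i,B,p')$, and $x$ must lie in $B\cap X_\sigma$. The load is then at most $D$ by the Light property.
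\end{proof}

\begin{lemma}[Small systems are congested]\label{lem:system}
If $|\PP|<\exp(L/8)$, then $\cg(\PP,d_\sigma)\ge Q/4$ for some $\sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the set of strings $\tau$ such that $P(x,p,\tau)\in\PP$ for some $(x,p)$. Then $|\mathcal T|\le|\PP|$. By Hoeffding's inequality, a uniformly random $\sigma$ is within Hamming distance $L/4$ of a fixed $\tau$ with probability at most $\exp(-L/8)$. By a union bound, some $\sigma$ differs from every $\tau\in\mathcal T$ in more than $L/4$ coordinates. Fix this $\sigma$.

For each $g$, take the cover of $X_\sigma$ given by the Heavy property. For each block $B$ of this cover, say from the $i$th test, and for each $p\in\Gamma$, put the gate $(g,1-\sigma_g,i,B,p)$ into a set $F$. Then
\[
|F|\le L\,|X_\sigma|\,|\Gamma|/Q .
\]

Consider a flow that routes $d_\sigma$ on $\PP$. By Lemma~\ref{lem:rigid}, each of its paths is $P(x,p,\tau)$ with $x\in X_\sigma$ and $\tau\in\mathcal T$. Whenever $\tau_g\ne\sigma_g$, this path uses a gate of $F$ in stage $g$, because $x$ lies in a block of the cover for $g$. So each path uses more than $L/4$ gates of $F$. The flow has total value $|X_\sigma||\Gamma|$, and the average load on $F$ is therefore at least
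\[
\frac{|X_\sigma|\,|\Gamma|\cdot L/4}{|F|}\ge\frac Q4 .\qedhere
\]
\end{proof}

\section{A Code from Low-Degree Polynomials}\label{sec:rm}

We now prove Theorem~\ref{thm:small}. It comes from the following code, which stores exponentially many bits in terms of the degree $r$.

\begin{lemma}[Polynomial code]\label{lem:rm}
Let $q\ge4$ be a power of two, and let $r\ge1$. There is an $(L,\ell,D,Q)$-congestion code over a set of size $u=q^{2r+1}$ with
\[
L=\binom{2r}{r}\log q,\qquad \ell=q^r/2,\qquad D=r,\qquad Q=q .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $q$ be the power of two with $C^2\le q<2C^2$, so that $q\le C^3$. Set
\[
r=\left\lfloor\frac{\log n}{24\log q}\right\rfloor\ge\left\lfloor\frac{\log n}{72\log C}\right\rfloor\ge1 .
\]
Apply Theorem~\ref{thm:reduction} to the code of Lemma~\ref{lem:rm}. We have $L\le 2^{2r}\log q\le q^{2r}$, so $T\le q^{3r}$. Also $u\le q^{3r}$. The graph thus has at most $6q^{21r}\le q^{24r}\le n$ vertices, and we add isolated vertices to reach $n$.

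Since $4r<\log n\le C$, we have $Q/(4D)=q/(4r)>C$. Every $C$-competitive system therefore has at least $\exp(L/8)$ paths. Finally, $\log q\ge2\log\log n\ge16$ for large $n$, and so
\[
\frac L8\ge\frac{2^r\log q}{8}\ge 2^{r+1}\ge n^{1/(72\log C)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rm}]
Let $U=\F_q^{2r}\times\F_q$. We read $\sigma$ as one field element $\sigma_A$ for each $r$-element set $A\subseteq[2r]$. An index $g$ is then a pair $(A,j)$, and $\sigma_g$ is the $j$th bit of $\sigma_A$. Define
\[
f_\sigma(z)=\sum_{A}\sigma_A\prod_{i\in A}z_i\qquad\text{and}\qquad X_\sigma=\{(z,f_\sigma(z)) : z\in\F_q^{2r}\}.
\]

\paragraph{Lines.}
Fix $A$. Let $\mathbf 1_A$ be its indicator vector, and let $Z_A$ be the set of points whose coordinate number $\min A$ is zero. Each point of $\F_q^{2r}$ can be written uniquely as $z+\xi\mathbf 1_A$ with $z\in Z_A$ and $\xi\in\F_q$. For $z\in Z_A$, consider the formal polynomial
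\[
\psi_z(\xi)=f_\sigma(z+\xi\mathbf 1_A).
\]
The term of $f_\sigma$ indexed by $A'$ contributes a polynomial of degree at most $|A\cap A'|$, which is less than $r$ unless $A'=A$. Hence $\psi_z$ has degree at most $r$, and its coefficient of $\xi^r$ is $\sigma_A$, for every $z$.

\paragraph{Tests.}
For each polynomial $\varphi(\xi)=\varphi_1\xi+\dots+\varphi_r\xi^r$ over $\F_q$, let $\pi_{A,\varphi}$ be the partition of $U$ into the blocks
\[
B_\varphi(z,w)=\{(z+\xi\mathbf 1_A,\ \varphi(\xi)+w):\xi\in\F_q\},\qquad z\in Z_A,\ w\in\F_q .
\]
The list $\Pi_{(A,j),b}$ consists of the tests $\pi_{A,\varphi}$ for which the $j$th bit of $\varphi_r$ is \emph{not} $b$. There are $q^r/2$ of them.

\paragraph{Light.}
Let $g=(A,j)$, and let $\pi_{A,\varphi}$ be in $\Pi_{g,\sigma_g}$. Then $\varphi_r\ne\sigma_A$. The points of $B_\varphi(z,w)\cap X_\sigma$ correspond to the roots of $\psi_z-\varphi-w$. This polynomial has degree exactly $r$, so there are at most $r$ such points.

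\paragraph{Heavy.}
For $z\in Z_A$, take $w=\psi_z(0)$ and $\varphi=\psi_z-w$. Then $\varphi_r=\sigma_A$, so $\pi_{A,\varphi}$ is in $\Pi_{g,1-\sigma_g}$. The block $B_\varphi(z,w)$ consists of the $q$ points of $X_\sigma$ above the line through $z$. These $|Z_A|=|X_\sigma|/q$ blocks cover $X_\sigma$.
\end{proof}

\section{A Code from Induced Matchings}\label{sec:rs}

In the previous section the ratio is a power of $n$ whose exponent shrinks as $r$ grows. This section proves Theorem~\ref{thm:poly}, using a code in which $Q/D$ stays a fixed power of $u$.

\begin{lemma}[Induced matching code]\label{lem:rs}
Suppose that there is an $(N,r,t)$-RS graph. Let $q\ge\max\{r,2\}$ be a power of two, and let $1\le k\le r$. There is an $(L,\ell,D,Q)$-congestion code over a set of size $u=q^{2N}$ with
\[
L=tk\log q,\qquad \ell=q^k/2,\qquad D=q^{k-1},\qquad Q=q^r .
\]
\end{lemma}

We apply it to the following known graphs.

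\begin{lemma}[Fischer et al.~\cite{FLNRRS02}]\label{lem:fischer}
For infinitely many $N$, there is an $(N,\lceil N/4\rceil,t)$-RS graph with $t=N^{\Omega(1/\log\log N)}$.
\end{lemma}

The matchings in~\cite{FLNRRS02} have $(1/3-o(1))N$ edges. Deleting the surplus edges from the graph keeps them induced.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take a graph from Lemma~\ref{lem:fischer} with $N$ large. Let $r=\lceil N/4\rceil$, let $q$ be the power of two with $r\le q<2r$, and set
\[
k=\lfloor r/10\rfloor\qquad\text{and}\qquad n=q^{9N}.
\]
Apply Theorem~\ref{thm:reduction} to the code of Lemma~\ref{lem:rs}. Since $tk\le tr\le N^2$, we have $L\le N^2\log q$. Also $T\le Lq^k$ and $3k\le N/10$. The number of vertices is thus at most $6L^3q^{3k+8N}\le n$, and we add isolated vertices to reach $n$.

Every system with fewer than $\exp(L/8)$ paths has competitive ratio at least
\[
\frac{Q}{4D}=\frac{q^{r-k+1}}{4}\ge q^{9r/10}\ge q^{9N/40}=n^{1/40}.
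\]
For large $N$ we have $k\ge N/45$, so $L\ge t\log n/405$ and $\exp(L/8)>n^{t/3240}$. We may therefore take $\kappa(n)=t/3240$. As $\log n=\Theta(N\log N)$, this is $(\log n)^{\Omega(1/\log\log\log n)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rs}]
Let the RS graph have sides $I$ and $I'$ and induced matchings $M_1,\dots,M_t$. Order the edges of each matching. Let $\Enc:\F_q^k\to\F_q^r$ be the Reed--Solomon encoding, which evaluates a polynomial of degree less than $k$ at $r$ fixed distinct points. The encodings of two distinct messages agree in at most $k-1$ coordinates.

We read $\sigma$ as $t$ messages $\sigma^{(1)},\dots,\sigma^{(t)}\in\F_q^k$. An index $g$ is a pair $(a,j)$, and $\sigma_g$ is the $j$th of the $k\log q$ bits of $\sigma^{(a)}$. Define a matrix $S_\sigma\in\F_q^{I'\times I}$ as follows. Its entry at the $e$th edge of $M_a$ is $\Enc(\sigma^{(a)})_e$, and its entries at non-edges are zero. Let
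\[
U=\F_q^I\times\F_q^{I'}\qquad\text{and}\qquad X_\sigma=\{(z,S_\sigma z):z\in\F_q^I\}.
\]

\paragraph{Tests.}
Fix $a$, and let the edges of $M_a$ be $(i_e,i'_e)$ for $e\in[r]$. Write $\bar z$ for the restriction of $z$ to $I\setminus\{i_1,\dots,i_r\}$. For $\varphi\in\F_q^k$, let $\pi_{a,\varphi}$ be the partition of $U$ into the fibers of the map
\[
(z,y)\ \longmapsto\ \Big(\bar z,\ \big(y_{i'_e}-\Enc(\varphi)_e\,z_{i_e}\big)_{e\in[r]}\Big).
\]
The list $\Pi_{(a,j),b}$ consists of the $q^k/2$ tests $\pi_{a,\varphi}$ for which the $j$th bit of $\varphi$ is not $b$.

Because $M_a$ is induced, $i_e$ is the only neighbor of $i'_e$ among $i_1,\dots,i_r$. So for $(z,y)\in X_\sigma$ we have
\begin{equation}\label{eq:rs}
y_{i'_e}-\Enc(\varphi)_e\,z_{i_e}=\big(\Enc(\sigma^{(a)})_e-\Enc(\varphi)_e\big)\,z_{i_e}+\lambda_e(\bar z),
\end{equation}
where $\lambda_e$ is a linear function determined by $\sigma$, $a$, and $e$.

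\paragraph{Light.}
Let $g=(a,j)$, and let $\pi_{a,\varphi}$ be in $\Pi_{g,\sigma_g}$. Then $\varphi\ne\sigma^{(a)}$, so the coefficient of $z_{i_e}$ in~\eqref{eq:rs} vanishes for at most $k-1$ indices $e$. For the points of $X_\sigma$ in one block, $\bar z$ is fixed, and so is each $z_{i_e}$ with a nonzero coefficient. The block thus contains at most $q^{k-1}$ points of $X_\sigma$.

\paragraph{Heavy.}
Take $\varphi=\sigma^{(a)}$, so that $\pi_{a,\varphi}$ is in $\Pi_{g,1-\sigma_g}$. By~\eqref{eq:rs}, the block of a point of $X_\sigma$ depends only on $\bar z$. Hence $q^{N-r}=|X_\sigma|/q^r$ blocks cover $X_\sigma$.
\end{proof}

\paragraph{An elementary substitute for Lemma~\ref{lem:fischer}.}
Any RS graphs with $r\ge N/4$ and $t\to\infty$ suffice to rule out polynomial size. The hypercube $\{0,1\}^t$ gives a well-known example~\cite{FHS17}. Its two sides are the strings of even and of odd weight, so $N=2^{t-1}$. Let $M_a$ consist of the edges that flip coordinate $a$ and whose even end has a $0$ there. An edge between an even and an odd vertex of $M_a$ must flip coordinate $a$, so $M_a$ is induced, and it has $N/2$ edges. The union of these matchings gives Theorem~\ref{thm:poly} with $\kappa(n)=\Omega(\log\log n)$.

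\section{Undirected Graphs with Vertex Capacities}\label{sec:vertex}

This section proves Theorem~\ref{thm:vertex}. Components can be treated separately, so let $G$ be connected, with $n\ge2$. Let $c$ be its positive integer vertex capacities, and let $W=c(V)\ge n$.

\subsection{The Expander Hierarchy}

\begin{definition}[Linked sets]
A vertex set $A$ is \emph{$\rho$-linked} in a subgraph $H$ if it is possible to send $c(x)c(y)/c(A)$ units from $x$ to $y$, for all $x,y\in A$ simultaneously, with congestion at most $\rho$ in $H$. The empty set is $\rho$-linked.
\end{definition}

The next lemma is a standard decomposition in the style of Chekuri, Khanna, and Shepherd~\cite{CKS05}. We prove it in Appendix~\ref{app:decomp}.

\begin{lemma}[Vertex expander decomposition]\label{lem:decomp}
Let $S\subseteq V$ and $0<\phi\le1$. There is a set $S'\subseteq V$ with $c(S')\le\phi\,c(S)$ such that, for every component $K$ of $G-S'$, the set $S\cap K$ is $\rho$-linked in $G[K]$, where $\rho=O(\phi^{-1}\log n\log W)$.
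\end{lemma}

Fix an integer $h\ge1$ and let $\phi=W^{-1/h}/2$. Start with $S_1=V$, and obtain $S_{i+1}$ by applying Lemma~\ref{lem:decomp} to $S_i$ in $G$. Then $c(S_{h+1})\le\phi^hW<1$, so $S_{h+1}=\emptyset$. From now on,
\[
\rho=O(W^{1/h}\log^2W)
\]
is the parameter from the lemma.

The sets $S_i$ need not be nested, so we define levels by taking a maximum, as in~\cite{LPS25}. The \emph{level} of $v$ is $\lev(v)=\max\{i:v\in S_i\}$. Let $K(v)$ be the component that contains $v$ in the subgraph induced by the vertices of level at most $\lev(v)$. The \emph{bag} of $v$ is the set of vertices of $K(v)$ whose level equals $\lev(v)$. The bags partition $V$.

\begin{lemma}[Oblivious routing inside bags]\label{lem:bags}
There are unit flows $\route(x,y)$ from $x$ to $y$, for all $x$ and $y$ in a common bag, with the following property. Let $d'$ be a demand on such pairs, where we allow $x=y$, and suppose that $\sum_y\big(d'(v,y)+d'(y,v)\big)\le\gamma\,c(v)$ for all $v$. Then the flow $\sum_{x,y}d'(x,y)\,\route(x,y)$ has congestion at most $\gamma\rho h$.
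\end{lemma}

\begin{proof}
Let $x$ and $y$ lie in a bag of level $i$. The set $K(x)$ is connected and avoids $S_{i+1}$, so it lies in one component $K$ of $G-S_{i+1}$. Thus $x,y\in A=S_i\cap K$. Since $A$ is $\rho$-linked, there are unit flows $f_{v,w}$ in $G[K]$, for $v,w\in A$, such that
\[
\sum_{v\in A}c(v)\sum_{w\in A}\frac{c(w)}{c(A)}\,f_{v,w}
\]
has congestion at most $\rho$. Fix these flows once for each $i$ and $K$.

We route through a random intermediate vertex, as in~\cite{VB81}. The flow $\route(x,y)$ picks $w\in A$ with probability $c(w)/c(A)$, follows $f_{x,w}$, and then follows $f_{y,w}$ backwards. The load that $d'$ creates from the level-$i$ bags in $K$ is at most that of the displayed sum with each $c(v)$ replaced by $\gamma c(v)$. The components $K$ of one level are disjoint, so each level contributes congestion at most $\gamma\rho$.
\end{proof}

\subsection{Rankings}

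\begin{definition}[Ranking]
Consider a function $\rk:V\to[k]$. A \emph{region of rank $j$} is a component of the subgraph induced by the vertices of rank at most $j$ that contains a vertex of rank exactly $j$. Its \emph{cells} are the nonempty intersections of its set of rank-$j$ vertices with the bags. We call $\rk$ a \emph{$(k,\omega)$-ranking} if every region has at most $\omega$ cells.
\end{definition}

Regions of the same rank are disjoint, and each vertex lies in exactly one cell of exactly one region. Theorem~\ref{thm:vertex} follows from the next two lemmas.

\begin{lemma}[Two rankings]\label{lem:rankings}
There is an $(h,1)$-ranking. For every integer $\Delta\ge2$, there is also a $(1+\lfloor\log_\Delta n\rfloor,\ h\Delta)$-ranking.
\end{lemma}

\begin{lemma}[Path systems from rankings]\label{lem:paths}
If there is a $(k,\omega)$-ranking, then there is a $(6\rho h+2k)$-competitive path system of size $W^{O(2^k\omega^2)}$.
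\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Let $W\le n^a$ for a constant $a$. For the first part, take $h=\lceil2a/\epsilon\rceil$ and the $(h,1)$-ranking. Then $\rho=O(n^{\epsilon/2}\log^2n)$, the ratio is $O(n^\epsilon)$, and the size is $W^{O(2^h)}=n^{2^{O(1/\epsilon)}}$.

For the second part, take $h=\lceil\log W\rceil$, so that $\rho=O(\log^2n)$. Use the second ranking with $\Delta=2^{\lceil\sqrt{\log n}\rceil}$. It has $k\le1+\sqrt{\log n}$ and $\omega=2^{O(\sqrt{\log n})}$. The ratio is $O(\log^3n)$, and the logarithm of the size is $O(2^k\omega^2\log W)=2^{O(\sqrt{\log n})}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rankings}]
The function $\lev$ is an $(h,1)$-ranking, by the definition of a bag. For the second ranking, let $\rk(v)$ be the integer $j$ with
\[
\Delta^{j-1}\le|K(v)|<\Delta^j .
\]
Consider a region $Y$ of rank $j$, and let $v$ be a vertex of largest level in $Y$. Since $Y$ is connected, $Y\subseteq K(v)$. Since $\rk(v)\le j$, we have $|K(v)|<\Delta^j$.

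For each $w\in Y$, the set $K(w)$ is connected, meets $K(v)$, and has no vertex of level above $\lev(v)$. Hence $K(w)\subseteq K(v)$. If $\rk(w)=j$, then $|K(w)|\ge\Delta^{j-1}$. Two vertices of the same level in different bags have disjoint sets $K(\cdot)$. Therefore the rank-$j$ vertices of $Y$ meet fewer than $\Delta$ bags of each level, and at most $h\Delta$ bags in all.
\end{proof}

\subsection{The Path System}

We finish by proving Lemma~\ref{lem:paths}.

\paragraph{Profiles.}
Let $Y$ be a region with cells $Y_1,\dots,Y_b$. A \emph{profile} of $Y$ is a $b\times b$ matrix $\mu$ whose entries lie in $\{1/n^2,\,2/n^2,\,\dots,\,W+1/n^2\}$. Consider the flows in $G[Y]$ that consist, for all $\alpha,\alpha'\in[b]$, of paths from $Y_\alpha$ to $Y_{\alpha'}$ with total value $\mu_{\alpha\alpha'}$. For each profile, fix such a flow $f_{Y,\mu}$ of least congestion.

\paragraph{Legs.}
A \emph{leg} is a triple $(x,y,\mu)$, where $x\in Y_\alpha$ and $y\in Y_{\alpha'}$ lie in cells of one region $Y$, and $\mu$ is a profile of $Y$. It defines a unit flow from $x$ to $y$ as follows.
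\begin{enumerate}
\item Among the paths of $f_{Y,\mu}$ from $Y_\alpha$ to $Y_{\alpha'}$, pick a path $P'$ with probability proportional to its value. Let $x'\in Y_\alpha$ and $y'\in Y_{\alpha'}$ be its ends.
\item Follow $\route(x,x')$, then $P'$, and then $\route(y',y)$.
\end{enumerate}
This is well defined because each cell lies within a bag.

\paragraph{Itineraries.}
An \emph{itinerary} is a sequence of at most $2^k$ legs in which the end of each leg is adjacent in $G$ to the start of the next. Concatenating the flows of its legs gives a unit flow. Shorten its walks to simple paths. The load vector is then a convex combination of indicator vectors of paths in $\mathbb R^V$. By Carath\'eodory's theorem, at most $n+1$ of these paths carry a unit flow with the same loads. We put these paths into $\PP$.

There are at most $n^2(n^2W+1)^{\omega^2}=W^{O(\omega^2)}$ legs, and hence $|\PP|\le W^{O(2^k\omega^2)}$. It remains to show that any demand $d$ with $\opt(d)=1$ can be routed along itineraries with congestion at most $6\rho h+2k$. Let $f$ be a flow of congestion $1$ that routes $d$.

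\paragraph{Splitting the optimal paths.}
We split each path $P$ of $f$ into \emph{segments} by the recursion of~\cite{HLSW25}. Let $j$ be the largest rank on $P$, and let $x$ and $y$ be the first and the last vertex of rank $j$ on $P$. The subpath from $x$ to $y$ is a segment. We recurse on the part before $x$ and the part after $y$, which contain only smaller ranks.

This partitions the vertices of $P$ into at most $2^k-1$ segments. A segment whose ends have rank $j$ lies in one region of rank $j$, and its ends lie in cells of that region. We assign the segment to this region, and give it the flow value of $P$.

\paragraph{Choosing the profiles.}
Fix a region $Y$ with $b$ cells. Let $m_{\alpha\alpha'}$ be the total value of its segments from $Y_\alpha$ to $Y_{\alpha'}$. The segments of $Y$ form a flow of congestion at most $1$ in $G[Y]$, and in particular $m_{\alpha\alpha'}\le W$. Define the profile
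\[
\mu^Y_{\alpha\alpha'}=\frac{\lfloor n^2m_{\alpha\alpha'}\rfloor+1}{n^2},\qquad\text{so that}\qquad m_{\alpha\alpha'}<\mu^Y_{\alpha\alpha'}\le m_{\alpha\alpha'}+\frac1{n^2}.
\]
The excess has total value at most $b^2/n^2\le1$, and it can be sent along arbitrary paths of the connected graph $G[Y]$. All capacities are at least $1$, so $f_{Y,\mu^Y}$ has congestion at most $2$.

Replace each segment from $x$ to $y$ that is assigned to $Y$ by the leg $(x,y,\mu^Y)$. Each path $P$ of $f$ becomes an itinerary with the same ends, and we send the value of $P$ along it. This routes $d$.

\paragraph{Congestion.}
The edges between consecutive legs add no vertex load, so there are two contributions.
\begin{enumerate}
\item \emph{The paths $P'$.} Each path of $f_{Y,\mu^Y}$ from $Y_\alpha$ to $Y_{\alpha'}$ receives a fraction $m_{\alpha\alpha'}/\mu^Y_{\alpha\alpha'}<1$ of its value. A vertex lies in at most one region of each rank, so these paths have congestion at most $2k$ in total.

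\item \emph{The flows $\route(x,x')$ and $\route(y',y)$.} They route a demand inside the bags. A vertex $v$ occurs as $x$ with total value at most $c(v)$, because $f$ has congestion $1$ and the segments of a path are disjoint. The same holds for $y$. It occurs as $x'$ only for the region of its own cell, and with total value at most $2c(v)$. The same holds for $y'$. Lemma~\ref{lem:bags} with $\gamma=6$ bounds the congestion by $6\rho h$.
\end{enumerate}
The sum is at most $6\rho h+2k$, which proves Lemma~\ref{lem:paths}.\qed

\section{Conclusions and Open Questions}

Allowing any polynomial number of candidate paths does not remove the polynomial lower bound for routing in directed graphs. The reason is that a demand can encode a long string, every bit of which selects a branch on the route of every active commodity. With vertex capacities in an undirected graph, an expander hierarchy limits how much information a single route needs, and the two models separate.

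\paragraph{Open questions.}
Theorem~\ref{thm:poly} gives a fixed polynomial ratio only up to slightly superpolynomial size, and Theorem~\ref{thm:small} stops short of exponential size. Can the ratio be $n^{\Omega(1)}$ for all systems of size $\exp(n^{\Omega(1)})$? By Theorem~\ref{thm:reduction}, it would be enough to construct a congestion code with $\ell=u^{O(1)}$, $L=u^{\Theta(1)}$, and $Q/D=u^{\Omega(1)}$.

For vertex capacities, we do not know whether polynomial or quasi-polynomial size allows a polylogarithmic ratio.

Lemma~\ref{lem:rigid} relies on each commodity having its own sink. Does a polynomial lower bound hold for all systems of polynomial size when there is only one sink?

\appendix

\section{Expander Decomposition with Vertex Capacities}\label{app:decomp}

We prove Lemma~\ref{lem:decomp}. The main tool is the flow-cut theorem for vertex capacities, due to Leighton and Rao~\cite{LR99} and Feige, Hajiaghayi, and Lee~\cite{FHL08}. Conventions about the ends of a path vary, so we include the argument of~\cite{FHL08} in the form that we need.

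We use the following form of Bourgain's theorem~\cite{Bou85}. There is a constant $\beta_0\ge1$ such that, for every pseudometric $\delta$ on at most $n$ points, some distribution on nonempty subsets $Y$ satisfies
\[
\mathbf E\,|\delta(x,Y)-\delta(y,Y)|\ge\frac{\delta(x,y)}{\beta_0\log n}\qquad\text{for all }x,y .
\]
Let $\beta=4\beta_0$.

\begin{lemma}[Flow or separator]\label{lem:flowcut}
Let $H$ be a connected subgraph of $G$, let $\rho\ge2$, and suppose that $A\subseteq V(H)$ is not $\rho$-linked in $H$. Then $V(H)$ has a partition $(V_1,Z,V_2)$ with $Z\ne\emptyset$ and no edge of $H$ between $V_1$ and $V_2$, such that
\[
c(Z)\le\frac{\beta\log n}{\rho}\cdot\min_{i\in\{1,2\}}c\big(A\cap(V_i\cup Z)\big).
\]
\end{lemma}

\begin{proof}
Write $w(x,y)=c(x)c(y)/c(A)$ for $x,y\in A$. By linear programming duality, there are vertex lengths $\lambda\ge0$ with $\sum_vc(v)\lambda(v)=1$ and $\sum_{x,y}w(x,y)\,\mathrm{dist}_\lambda(x,y)>\rho$. Here the length of a path is the sum over all of its vertices.

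Let $\delta$ be the shortest-path pseudometric of $H$ in which an edge $\{v,v'\}$ has length $(\lambda(v)+\lambda(v'))/2$. Then $\mathrm{dist}_\lambda(x,y)=\delta(x,y)+(\lambda(x)+\lambda(y))/2$, and so
\[
\sum_{x,y}w(x,y)\,\delta(x,y)>\rho-1\ge\rho/2 .
\]
By Bourgain's theorem, some function $F=\delta(\cdot,Y)$ has $\sum_{x,y}w(x,y)|F(x)-F(y)|>2\rho/(\beta\log n)$.

For $\theta\in\mathbb R$, let $Z_\theta=\{v:|F(v)-\theta|\le\lambda(v)/2\}$. Let $V_1$ and $V_2$ consist of the remaining vertices with $F(v)<\theta$ and $F(v)>\theta$, respectively. No edge joins $V_1$ to $V_2$, because $F$ is $1$-Lipschitz for $\delta$. Let $m(\theta)$ be the minimum in the statement for this partition. We have $\int c(Z_\theta)\,d\theta=1$, while
\[
\int m(\theta)\,d\theta\ \ge\ \int\frac{c(A\cap\{F\le\theta\})\cdot c(A\cap\{F>\theta\})}{c(A)}\,d\theta\ =\ \frac12\sum_{x,y}w(x,y)|F(x)-F(y)|\ >\ \frac{\rho}{\beta\log n}.
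\]
Hence some $\theta$ has $m(\theta)>0$ and $c(Z_\theta)\le(\beta\log n/\rho)\,m(\theta)$. As $H$ is connected and $m(\theta)>0$, the set $Z_\theta$ is nonempty.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $\eta=\phi/(2\log W)\le1/2$ and $\rho=\beta\log n/\eta$. Start with $S'=\emptyset$. While there is a component $K$ of $G-S'$ such that $A=S\cap K$ is not $\rho$-linked in $G[K]$, apply Lemma~\ref{lem:flowcut} to $G[K]$ and $A$, and add $Z$ to $S'$. The process ends because $Z\ne\emptyset$.

Consider one step, and assume that $c(A\cap V_1)\le c(A\cap V_2)$. Then $c(Z)\le\eta\,(c(A\cap V_1)+c(Z))$, and therefore $c(Z)\le2\eta\,c(A\cap V_1)$. Charge $2\eta\,c(v)$ to each $v\in A\cap V_1$. Each time $v$ is charged, the total capacity of the vertices of $S$ in its component drops by at least half. This capacity lies between $1$ and $W$, so $v$ is charged at most $\log W$ times. It follows that $c(S')\le2\eta\log W\cdot c(S)=\phi\,c(S)$.
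\end{proof}

\end{document}
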